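# Curvature and Hessian estimates for $\sigma_k$ equations with gradient dependence, for every $k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the global curvature estimate for closed star-shaped $k$-convex hypersurfaces in $\mathbb R^{n+1}$ satisfying $\sigma_k(\kappa)=f(x,\nu)>0$, for all $2\le k\le n$. This answers a question of Guan, Li and Li, which was open for $3\le k<n/2$. We need $f$ to be only Hölder continuous. If $\sigma_k(\kappa)$ is merely bounded between positive constants, we obtain a $C^{1,\alpha}$ estimate. We also prove the global Hessian estimate for $\sigma_k^{1/k}(\nabla^2u+A(x,u,du))=f(x,u,du)$ on compact Riemannian manifolds, for every $k$ and every positive Lipschitz $f$, under the weak Ma–Trudinger–Wang condition and Qiao's pseudo-subsolution condition.

## 1. Introduction

Throughout, $2\le k\le n$, and $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$ is the Gårding cone of vectors or symmetric matrices. A hypersurface is *$k$-convex* if its principal curvature vector $\kappa$ lies in $\Gamma_k$. We write $\nu$ for the outer normal; spheres have positive curvature.

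Guan, Li and Li [GLL, Remark 3.5] asked whether a $C^1$ bound implies a global $C^2$ bound for admissible solutions of
$$\sigma_k(\kappa)=f(x,\nu)\qquad\text{and}\qquad \sigma_k(D^2u)=f(x,u,Du),$$
with no structural condition on $f>0$. The case $k=n$ is classical. For $f\in C^2$, the estimate was known in the following cases.

* $k=2$: Guan–Ren–Wang [GRW]; see also Spruck–Xiao [SX].
* $k=n-1$ and $k=n-2$: Ren–Wang [RW1, RW2].
* $k\ge n/2$: Yan [Yan], and independently Yang [Yang] for $k>n/2$.
* Any $k$, if the solution is assumed convex or semiconvex: [GRW, Lu, Z].

On closed Riemannian manifolds, Qiao [Q, Theorem 1.4] proved the estimate for augmented Hessian equations when $k\in\{2,n-1,n\}$. We remove the restriction on $k$ from these results.

**Theorem 1.** *Let $M=\partial\Omega\subset\mathbb R^{n+1}$ be a closed $k$-convex $C^2$ hypersurface on which*
$$|x|\le\Lambda,\qquad \langle x,\nu\rangle\ge\Lambda^{-1},\qquad \Lambda^{-1}\le\sigma_k(\kappa)\le\Lambda .$$

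*(i) There are $\alpha>0$ and $C$, depending only on $n,k,\Lambda$, such that $|\nu(x)-\nu(x')|\le C|x-x'|^\alpha$ on $M$.*

*(ii) If $\sigma_k(\kappa)=f(x,\nu)$ with $f\in C^{0,\gamma}$, $0<\gamma\le1$, then $|\kappa|\le C(n,k,\Lambda,\gamma,\|f\|_{C^{0,\gamma}})$.*

For smooth $f$, higher estimates follow from the Evans–Krylov and Schauder theories.

Part (i) is an analogue of Caffarelli's $C^{1,\alpha}$ theorem [C] for the Monge–Ampère equation. For nonconvex solutions of Hessian equations, such estimates were recently obtained when $k=2$ [He, Ly1]. For general $k$, Lyu [Ly2] treats $\sigma_k(D^2u)=f(x)$ with $f$ continuous or Hölder continuous.

Next let $(\overline\Omega,g)$ be a smooth compact Riemannian $n$-manifold, with possibly empty boundary. Put $G=\sigma_k^{1/k}$ and consider
$$G(W)=f(x,u,du),\qquad W=\nabla^2u+A(x,u,du)\in\Gamma_k. \tag{1.1}$$
Here $A(x,t,p)$ is a smooth symmetric 2-tensor satisfying the weak Ma–Trudinger–Wang condition
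$$A_{ij,p_lp_m}v^iv^j\eta_l\eta_m\le0\quad\text{whenever }\eta(v)=0. \tag{1.2}$$
Let $F=DG(W)$ and $\mathcal L\phi=F^{ij}(\nabla_{ij}\phi+A_{ij,p_l}\nabla_l\phi)$. The pseudo-subsolution condition of [Q] provides $\underline u\in C^2(\overline\Omega)$, $\delta_1>0$ and $M_1\geq 0$ with
$$\mathcal L(\underline u-u)\ge\delta_1\operatorname{tr}F-M_1\lambda_{\min}(F)-M_1. \tag{1.3}$$

**Theorem 2.** *Let $f>0$ be locally Lipschitz, and let $u\in C^3(\Omega)\cap C^2(\overline\Omega)$ solve (1.1). Assume (1.2) and (1.3). Then $|\nabla^2u|\le C$.*

*The constant depends only on $k$, $(\overline\Omega,g)$, $A$, $\|u\|_{C^1}$, $\|\underline u\|_{C^1}$, $\delta_1$, $M_1$, on $\inf f$ and $\|f\|_{C^{0,1}}$ over the relevant compact set, and, if $\partial\Omega\neq\emptyset$, on $\max_{\partial\Omega}|\nabla^2u|$.*

Thus Theorem 1.4 of [Q], and with it the $C^{2,\gamma}$ estimate [Q, Theorem 1.7], holds for every order. In Euclidean space with $A=0$, the function $\underline u=|x|^2/2$ satisfies $\mathcal L(\underline u-u)=\operatorname{tr}F-f$. So (1.3) is automatic, and we obtain:

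**Corollary 3.** *Let $\Omega\subset\mathbb R^n$ be smooth and bounded, and let $f>0$ be locally Lipschitz. If $u\in C^3(\Omega)\cap C^2(\overline\Omega)$ satisfies $D^2u\in\Gamma_k$ and $\sigma_k(D^2u)=f(x,u,Du)$, then*
$$\max_{\overline\Omega}|D^2u|\le C\big(k,\Omega,f,\|u\|_{C^1},\max_{\partial\Omega}|D^2u|\big).$$

This is the reduction to the boundary described as a long-standing question in the introduction of [Q]. We do not claim linear dependence on the boundary term.

**Method.** The maximum principle for $\log\kappa_{\max}$ produces third-order terms with coefficients $(\kappa_1+\kappa_i)/(\kappa_1-\kappa_i)$. These can be negative when $k<n/2$. We avoid them by never differentiating the equation twice.

We first maximize a nonlocal $C^{1,\alpha}$ quotient with $\alpha$ small. At the maximum, the solution is strongly curved at a central point. At the outer points it is flatter by a factor $\alpha$ in one direction. By Lemma 4 below, this is incompatible with two-sided bounds on $\sigma_k$. A second run of the same argument, with an almost quadratic profile, gives the $C^2$ bound. For hypersurfaces, the quotient is built from the convex envelope of $|x|^2$ restricted to $M$.

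The argument belongs to the tradition of the multi-point maximum principles of Ishii–Lions [IL] and Andrews [An], and of the convex envelope method [ALL]. Hung, Liu and Trudinger [HLT] recently used a three-point maximum principle, with a moving middle point and a concave profile, to prove interior estimates. Our second run is close to theirs in spirit.

## 2. Preliminaries

We identify symmetric matrices with quadratic forms and write $B(v)=B(v,v)$. For $B\in\Gamma_k$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, let $T_B=D\sigma_k(B)$. Its eigenvalues are $T_i=\sigma_{k-1}(\lambda|i)>0$, and the least of them is $m(B):=T_1$.

We use the following standard facts; see [W] and [Q, Section 2]. The cone $\Gamma_k$ is convex and is preserved by adding nonnegative matrices. On it, $|B|\le\operatorname{tr}B$, and $G$ is increasing, concave and homogeneous of degree one. Hence
$$DG(W)\cdot W=G(W),\qquad DG(W)\cdot V\ge G(V)\qquad(V,W\in\Gamma_k). \tag{2.1}$$
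Restrictions of $B$ to hyperplanes lie in $\Gamma_{k-1}$. Moreover,
$$\sigma_k(B+\zeta\otimes\zeta)=\sigma_k(B)+T_B(\zeta),\qquad T_B(\zeta)=\sigma_{k-1}(B|_{\zeta^\perp})\ \text{ if }|\zeta|=1, \tag{2.2}$$
$$\lambda_1m(B)\ge\tfrac kn\sigma_k(B), \tag{2.3}$$
$$\sigma_k(B)=\lambda_iT_i+\sigma_k(\lambda|i),\qquad \sigma_k(\lambda|i)\le CT_i^{k/(k-1)}. \tag{2.4}$$
The last inequality is Maclaurin's.

**Lemma 4.** *For each $L\ge1$ there is $c_0=c_0(n,k,L)>0$ with the following property. If $B\in\Gamma_k$ and $e,\zeta\in\mathbb R^n$ satisfy*
$$|B|\le L,\qquad |e|\le L,\qquad |\langle e,\zeta\rangle|\ge1,\qquad T_B(\zeta)\le L\sigma_k(B),$$
*then $\max\{B(e),T_B(\zeta)\}\ge c_0$.*

*Proof.* Diagonalize $B$. By Cauchy–Schwarz and (2.4),
$$1\le T_B(\zeta)\sum_i\frac{e_i^2}{T_i}\le L\sum_ie_i^2\frac{\sigma_k(B)}{T_i}\le L\,B(e)+CL^3\max_i\sigma_k(\lambda|i)_+^{1/k}. \tag{2.5}$$
If the lemma fails, there is a sequence with $\limsup B(e)\le0$ and $T_B(\zeta)\to0$. Since $|\zeta|\ge1/L$, we have $m(B)\to0$, and then $\sigma_k(B)\to0$ by (2.3). A subsequential limit $\lambda$ therefore satisfies $\sigma_{k-1}(\lambda|1)=\sigma_k(\lambda|1)=0$.

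The real-rooted polynomial $p(t)=\prod_{i\ge2}(1+t\lambda_i)$ then has degree at most $k-2$. Otherwise $0$ would be a multiple root of the nonzero polynomial $p^{(k-1)}$, and hence, by Rolle's theorem, a root of $p$. So $\lambda$ has at most $k-1$ nonzero entries, and every $\sigma_k(\lambda|i)$ vanishes. This contradicts (2.5). ∎

**Lemma 5.** *For $B\in\Gamma_k$ and any $i,j$, either $T_i\le4kT_j$ or $\lambda_i^2T_i\le16k\lambda_j^2T_j$.*

*Proof.* Let $i\ne j$ and $a_l=\sigma_l(\lambda|ij)$. Then $a_{k-2}>0$, and
$$T_i=a_{k-1}+\lambda_ja_{k-2},\qquad T_j=a_{k-1}+\lambda_ia_{k-2}.$$
As in [Yang], Newton's inequality gives
$$T_iT_j=\sigma_ka_{k-2}+a_{k-1}^2-a_ka_{k-2}\ge a_{k-1}^2/k.$$
If $T_i>4kT_j$, it follows that $\lambda_ja_{k-2}\ge T_i/2$ and $|\lambda_i|a_{k-2}\le2\sqrt{kT_iT_j}$. Dividing these inequalities proves the claim. ∎

**Two profiles.** We use functions $\omega$ with $\omega(0)=0$ of two kinds:
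$$\text{(I)}\quad\omega'(r)=r^\alpha,\quad 0<\alpha\le\tfrac1{10};\qquad\qquad\text{(II)}\quad\omega'(r)=\frac{r^{1-\epsilon}}{1+r^\beta},\quad 0<\epsilon,\beta\le\tfrac1{20}.$$
Put $\theta=1-r\omega''/\omega'$ and $\rho=r\omega'/\omega$. In case (I), $\theta=1-\alpha$ and $\rho=1+\alpha$. In case (II),
$$\theta=\epsilon+\frac{\beta r^\beta}{1+r^\beta}\le0.1,$$
so $\omega'/r^{0.9}$ increases and $\omega'/r$ decreases. Thus in both cases
$$1\le\rho\le2,\qquad\rho+\theta\ge1.9,\qquad \omega(r)/r^2\to\infty\ \text{ as }r\to0. \tag{2.6}$$
On bounded intervals, $\omega'(r)\ge cr$ uniformly in the parameters. The parameter $\epsilon$ only ensures that certain suprema are attained, and no estimate will depend on it. In case (II), $\lim_{\epsilon\to0}\omega(r)\le r^2/2$.

## 3. Proof of Theorem 1

Let $h_x$ be the second fundamental form of $M$, and put $\varphi(x)=G(h_x)$. Constants $c,C$ depend only on $n,k,\Lambda$, except in §3.4, where they may also depend on $\gamma$ and $\|f\|_{C^{0,\gamma}}$. In particular they do not depend on $\alpha$.

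### 3.1. The variance function

For $z\in\Omega$ define
$$P(z)=\min\Big\{\sum t_i|x_i-z|^2:\ x_i\in M,\ t_i>0,\ \sum t_i=1,\ \sum t_ix_i=z\Big\}.$$
Then $P+|z|^2$ is the convex envelope of $|x|^2$ restricted to $M$. The minimum is attained by Carathéodory's theorem, and $P$ is continuous in $\Omega$.

With $d=\operatorname{dist}(\cdot,M)$, we have $P\ge d^2$. Also $P(z)\ge s^2-|z-O|^2$ for every ball $B_s(O)\subset\Omega$. Since $M$ is $C^2$, this gives $P\ge c_Md$ for some $c_M>0$. We use this last bound only qualitatively.

Fix $z$ and a minimizing combination. Put $r=\sqrt{P(z)}$, $\nu_i=\nu(x_i)$ and $\bar\varphi=\sum t_i\varphi(x_i)$.

**Lemma 6.** *There are a point $O$ and a radius $R$ with $x_i=O+R\nu_i$ and $R^2=r^2+|z-O|^2$. There is also a quadratic form $\mathcal A$ on $\mathbb R^{n+1}$ with the following properties.*

*(a) $P(z+\zeta)+|z+\zeta-O|^2\le R^2+\mathcal A(\zeta)+o(|\zeta|^2)$.*

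*(b) Give $\mathbb R^{n+1}$ the Euclidean structure*
$$\|\zeta\|^2=|\zeta|^2+r^{-2}\langle z-O,\zeta\rangle^2,$$
*and set $\mathcal X=\|\cdot\|^2-\mathcal A$. Then $0\le\mathcal A\le n\|\cdot\|^2$. In this structure, on each hyperplane $\Pi$ with unit normal $N$, we can write $\mathcal X|_\Pi=\bar H+D$, where*
$$\bar H\in\Gamma_k,\quad\bar H\le I,\quad G(\bar H)\ge R\bar\varphi,\qquad D\ge0,\quad\operatorname{tr}D\ge\mathcal A(N).$$

*Proof.* Let $2O$ be a subgradient of $P+|\cdot|^2$ at $z$. The subgradient inequality gives $|x-O|^2\ge R^2:=r^2+|z-O|^2$ on $M$. Since $\sum t_i|x_i-O|^2=R^2$, equality holds at each $x_i$. The open ball $B_R(O)$ contains $z$ and misses $M$, so it lies in $\Omega$. Hence $x_i=O+R\nu_i$, and
$$A_i:=I-Rh_{x_i}\ge0\quad\text{on }T_{x_i}M.$$

Let $\mathcal V=\operatorname{span}\{x_i-x_j\}$. Write $\nu_i=\ell_i+\mathbf m$, where $\ell_i\in\mathcal V$ and $\mathbf m\perp\mathcal V$ is independent of $i$. All $\ell_i$ have the same length $s$. With $\bar\ell=\sum t_i\ell_i$, we have $\bar\ell+\mathbf m=(z-O)/R$, and so
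$$s^2=|\bar\ell|^2+r^2/R^2>0.$$
Decompose $\zeta=\zeta^{\mathcal V}+\zeta^\perp$ and define
$$C_i\zeta=\zeta^\perp-s^{-2}\langle\mathbf m,\zeta\rangle\ell_i,\qquad \mathcal A(\zeta)=\sum t_iA_i(C_i\zeta).$$
Then $C_i\zeta\in T_{x_i}M$ and $\zeta-C_i\zeta\in\mathcal V$. By Cauchy–Schwarz,
$$\langle\mathbf m,\zeta\rangle^2=\Big(\frac{\langle z-O,\zeta\rangle}R-\langle\bar\ell,\zeta^{\mathcal V}\rangle\Big)^2\le s^2\Big(\frac{\langle z-O,\zeta\rangle^2}{r^2}+|\zeta^{\mathcal V}|^2\Big).$$
Therefore
$$|C_i\zeta|\le\|\zeta\|. \tag{3.1}$$

(a) Consider the map $(x_i',t_i')\mapsto\sum t_i'x_i'$, where $x_i'\in M$ and $\sum t_i'=1$. Its differential is $(v_i,\dot t_i)\mapsto\sum t_iv_i+\sum\dot t_ix_i$. Since $\zeta-\sum t_iC_i\zeta\in\mathcal V$, this differential has a linear right inverse with $v_i=C_i\zeta$. The implicit function theorem gives convex combinations $z+\zeta=\sum t_i'x_i'$ with
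$$x_i'=x_i+C_i\zeta+o(|\zeta|),\qquad t_i'=t_i+O(|\zeta|).$$
Taylor expansion on $M$ gives $|x_i'-O|^2=R^2+A_i(C_i\zeta)+o(|\zeta|^2)$. The left side of (a) is at most $\sum t_i'|x_i'-O|^2$, which proves (a).

(b) By (3.1), $C_i$ is a contraction. So the form $A_i(C_i\,\cdot)\ge0$ has trace at most $\operatorname{tr}A_i<n$. This gives the bounds on $\mathcal A$.

Let $\hat C=C_i|_\Pi$. The matrix $\hat C^*A_i\hat C$ has the same eigenvalues as $A_i^{1/2}\hat C\hat C^*A_i^{1/2}\le A_i$. Hence
$$I-\hat C^*A_i\hat C=H_i+D_i,$$
where $H_i$ has the eigenvalues of $Rh_{x_i}$ and $D_i\ge0$. Moreover,
$$\operatorname{tr}D_i=\operatorname{tr}A_i-\operatorname{tr}(\hat C^*A_i\hat C)\ge A_i(C_iN).$$
Take $\bar H=\sum t_iH_i$ and $D=\sum t_iD_i$, and use the concavity of $G$. ∎

### 3.2. The extremal configuration

Let $a=1/(2\Lambda)$. Since $\langle x-b,\nu\rangle>0$ on $M$ for $|b|<2a$, the domain $\Omega$ is star-shaped about every such $b$. So for $y\in M$, $|b|\le a$ and $0<\delta\le1$, the point
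$$z=(1-\delta)y+\delta b$$
lies in $\Omega$ and satisfies $d(z)\ge a\delta$. For either profile, define
$$K=\sup\Big\{\frac{\delta}{\omega(\sqrt{P(z)})}:\ y\in M,\ |b|\le a,\ 0<\delta\le\tfrac12\Big\}.$$
Our aim is to bound $K$.

Because $P(z)\ge c_Ma\delta$, the quotient tends to zero uniformly as $\delta\to0$, by (2.6). So the supremum is attained. Fix a maximizer, apply Lemma 6 at $z$, and put $J=K\omega'(r)$. Then
$$a\delta\le r\le C,\qquad\delta\le Jr\le2\delta,\qquad J\le C.$$
If $\delta=1/2$, then $r\ge c$ and $K\le C$. From now on assume $\delta<1/2$.

Let $\Phi(\delta')=[\omega^{-1}(\delta'/K)]^2$. Then $\Phi'(\delta)=2r/J$ and $\Phi''(\delta)=2\theta/J^2$, where $\theta=\theta(r)$. For nearby $z'=(1-\delta')y'+\delta'b'$, maximality and Lemma 6(a) give
$$\Phi(\delta')+|z'-O|^2\le R^2+\mathcal A(z'-z)+o(|z'-z|^2), \tag{3.2}$$
with equality at the maximizer.

**First variations.** Varying $y$ gives $z-O=R_0\nu_0$ for some real $R_0$, where $\nu_0=\nu(y)$. Varying $\delta$ gives $R_0\langle y-b,\nu_0\rangle=r/J$, so $R_0>0$. Varying $b$ then gives $b=a\nu_0$. Since $R^2=R_0^2+r^2$, we obtain
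$$c\,\frac rJ\le R_0\le C\,\frac rJ,\qquad 1\le\frac R{R_0}\le1+CJ^2,\qquad \eta:=\frac{a\delta}{R_0}\ge cJ^2. \tag{3.3}$$

Let $\Pi_0=T_yM$. The two norms agree on $\Pi_0$, and $N=-(r/R)\nu_0$ is a unit normal to $\Pi_0$ for $\|\cdot\|$. The vector $E=J(b-y)$ satisfies $\langle z-O,E\rangle=-r$. Hence
$$E=E^T+(R/R_0)N,\qquad E^T\in\Pi_0,\quad|E^T|\le CJ. \tag{3.4}$$

**Second variations.** Let $v,w\in\Pi_0$ and $\tau\in\mathbb R$. Move $y$ in $M$ with velocity $v/(1-\delta)$, move $b$ in $\partial B_a$ with velocity $w/\delta$, and move $\delta$ linearly with velocity $J\tau$. Then
$$\dot z=v+w+\tau E,\qquad\langle z-O,\ddot z\rangle=-H(v)-|w|^2/\eta,\qquad H:=\frac{R_0h_y}{1-\delta}.$$
The second-order terms in (3.2) give $\theta\tau^2+|\dot z|^2-H(v)-|w|^2/\eta\le\mathcal A(\dot z)$. Since $\|\dot z\|^2=|\dot z|^2+\tau^2$, this is the key inequality
$$\boxed{\ \mathcal X(v+w+\tau E)\le H(v)+|w|^2/\eta+(1-\theta)\tau^2.\ } \tag{3.5}$$

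Write $X=\mathcal X|_{\Pi_0}=\bar H+D$ as in Lemma 6(b). By (3.5), $X\le H$ and $\mathcal X(E)\le1-\theta$. Since $\|E\|\ge1$, we get $\mathcal A(E)\ge\theta$. Also $\|E-N\|\le CJ$ by (3.3) and (3.4). Thus
$$\operatorname{tr}D\ge\mathcal A(N)\ge\theta-CJ,\qquad \sigma_k(X)\le\sigma_k(H)\le CR^k. \tag{3.6}$$

### 3.3. Proof of (i)

Use profile (I). We first show that
$$m(X)\le CR^k. \tag{3.7}$$
Let $\lambda_1$ be the largest eigenvalue of $X$, with unit eigenvector $e_1$. By (3.6), there is $J_0=J_0(n,k,\Lambda)>0$ such that $J\le J_0$ implies $\operatorname{tr}D\ge1/2$.

*Case $J\le J_0$.* There is a unit vector $e$ with $D\ge\frac1{2n}e\otimes e$. Then $X-\frac1{2n}e\otimes e\in\Gamma_k$. By (2.2),
$$\sigma_k(X)\ge\tfrac1{2n}T_X(e)\ge\tfrac1{2n}m(X),$$
and (3.7) follows from (3.6).

*Case $J>J_0$.* Both $|X|$ and $\mathcal A(N)$ are at most $\operatorname{tr}X$. Expand $\mathcal X(E)$ using (3.4), and apply Cauchy–Schwarz to $\mathcal A(E^T,N)$. This gives
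$$\tfrac1{10}\ge\mathcal X(E)\ge1-C\big(\operatorname{tr}X+\sqrt{\operatorname{tr}X}\big).$$
Hence $\lambda_1\ge c$. Taking $\tau=0$ and $w=\eta\lambda_1\langle v,e_1\rangle e_1$ in (3.5) gives $H\ge X+\eta\lambda_1^2e_1\otimes e_1$. Therefore $\sigma_k(H)\ge\eta\lambda_1^2m(X)\ge c\,m(X)$. This proves (3.7).

Now work in the structure $\|\cdot\|$. Let
$$\Sigma=\Pi_0\cap e_1^\perp,\qquad \Pi=\Sigma\oplus\mathbb RE,\qquad B=\mathcal X|_\Pi,$$
and let $\zeta$ be a unit normal to $\Sigma$ inside $\Pi$. Lemma 6(b) gives $B\in\Gamma_k$, $|B|\le C$ and $\sigma_k(B)\ge cR^k$.

By (3.4), $\|E\|\le C$. The component of $E$ along $\zeta$ has length $\operatorname{dist}(E,\Sigma)\ge\operatorname{dist}(E,\Pi_0)\ge1$. By (2.2), (3.7) and (3.5),
$$T_B(\zeta)=\sigma_{k-1}(X|_\Sigma)=m(X)\le CR^k\le C\sigma_k(B),\qquad B(E)\le\alpha.$$
Lemma 4 yields $\max\{\alpha,CR^k\}\ge c_0$, with $c_0$ independent of $\alpha$. Fix $\alpha=\min\{c_0/2,1/10\}$. Then $R\ge c$, and (3.3) gives $Kr^{\alpha-1}=J/r\le C$. Hence $K\le C$.

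It remains to convert this bound into the stated estimate. By the star-shapedness, $M$ is locally the graph of a function $u$, with $\Omega$ above it. The graphs are defined on balls of controlled radius and have controlled Lipschitz constant.

Suppose the midpoint $z$ of two nearby points $x_1,x_2\in M$ lies in $\Omega$. Write $z=(1-\delta)y$ with $y\in M$. Then $a\delta\le d(z)\le\Lambda\delta$ and $P(z)\le|x_1-x_2|^2/4$. So for either profile the definition of $K$ gives
$$u(x+\xi)+u(x-\xi)-2u(x)\le CK\omega(C|\xi|). \tag{3.8}$$

For profile (I), summing (3.8) over dyadic scales gives $u-l_x\le Cs^{1+\alpha}$ on $B_{4s}(x)$, where $l_x$ is the affine tangent function at $x$. The mean curvature is positive, so $a^{ij}u_{ij}\ge0$ for uniformly elliptic coefficients $a^{ij}$. Apply the weak Harnack inequality [GT, Theorem 9.22] to the nonnegative supersolution $l_x-u+Cs^{1+\alpha}$. For some $p>0$ it gives
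$$\Big(s^{-n}\int_{B_{2s}(x)}|u-l_x|^p\Big)^{1/p}\le Cs^{1+\alpha}.$$
If $|x-x'|=s$, the affine function $l_x-l_{x'}$ satisfies the same bound on $B_s(x)$. Hence $|Du(x)-Du(x')|\le Cs^\alpha$. This proves (i).

### 3.4. Proof of (ii)

Use profile (II) with $\beta=\alpha\gamma/2$. The bound already proved for profile (I) holds at the new maximizer. It gives $\delta\le Cr^{1+\alpha}$, so $J\le Cr^\alpha$.

Since $\bar H\le I$, (2.2) and (2.3) give
$$\Big(\frac{R\varphi(y)}{1-\delta}\Big)^k\ge\sigma_k(H)\ge\sigma_k(\bar H)+\frac{\operatorname{tr}D}n\,m(\bar H)\ge(R\bar\varphi)^k\Big(1+\frac k{n^2}\operatorname{tr}D\Big).$$
With (3.6), this yields $\theta\le C(J+\delta+|\varphi(y)-\bar\varphi|)$. Furthermore,
$$\sum t_i|x_i-y|^2=r^2+|z-y|^2\le Cr^2,\qquad\sum t_i|\nu_i-\nu_0|^2=2\Big(1-\frac{R_0}R\Big)\le CJ^2.$$
Hölder continuity of $f$ and Jensen's inequality give $|\varphi(y)-\bar\varphi|\le C(r+J)^\gamma$. Therefore
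$$cr^\beta\le\theta\le Cr^{2\beta}.$$
So $r\ge c$, and $K=\delta/\omega(r)\le C$ independently of $\epsilon$. Letting $\epsilon\to0$ in (3.8) gives $D^2u\le CI$. Thus the principal curvatures are bounded above. Their sum is positive, so they are also bounded below. ∎

## 4. Proof of Theorem 2

### 4.1. Extension across the boundary

Suppose $\partial\Omega\ne\emptyset$. Embed $\overline\Omega$ in a closed Riemannian manifold and extend $A$ smoothly. We claim that $u$ has a $C^1$ extension to an outer collar of controlled width, which is $C^2$ outside $\overline\Omega$ and satisfies there
$$|\nabla^2u|\le C,\qquad W\in\Gamma_k,\qquad G(W)\ge\max_{\overline\Omega}f(x,u,du). \tag{4.1}$$

The outer normal derivative $u_\nu$ has controlled Lipschitz norm on $\partial\Omega$. Mollify it at scale $t$, using a partition of unity. This gives a smooth function $b(z,t)$, $t>0$, with
$$|b-u_\nu|\le Ct,\qquad |\partial b|\le C,\qquad |\partial^2b|\le C/t.$$
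In Fermi coordinates $(z,d)$, $d>0$, set
$$u(z,d)=u(z)+d\,b(z,L_1d)+L_2d^2.$$

On $\partial\Omega$, $W$ lies in a controlled compact subset of $\Gamma_k$. So its tangential block $W'$ lies in a controlled compact subset of $\Gamma_{k-1}$. Up to errors $O_{L_1,L_2}(d)$, the extension satisfies
$$W'(z,d)=W'(z,0)+O(1/L_1),\qquad W_{dd}=2L_2+O(L_1),$$
and its mixed entries are $O(1)$. Also $\sigma_j(W)=W_{dd}\sigma_{j-1}(W')+O(1)$ for $j\le k$. Choose $L_1$ large, then $L_2$ large, then the collar thin. This gives (4.1).

### 4.2. The two-point function

Let $\phi=\underline u-u$ and $\chi=e^{-N\phi}$, where $N$ will be fixed below. For a small controlled $r_0$, and for $y\in\overline\Omega$ and $\xi\in T_y\overline\Omega$ with $0<|\xi|\le r_0$, put
$$\mathcal D_u(y,\xi)=u(\exp_y\xi)-u(y)-du_y(\xi),\qquad K=\sup\frac{\mathcal D_u(y,\xi)}{\chi(y)\,\omega(|\xi|)}.$$
If $K>0$, it is attained, because $u\in C^{1,1}$ and (2.6) holds. We bound $K$ first for profile (I), with a suitable $\alpha$. We then bound it for profile (II), uniformly in $\epsilon$.

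Suppose instead that $K\to\infty$ along a sequence of solutions obeying the same bounds. In case (II), $\epsilon$ may vary along the sequence. The symbol $o(\cdot)$ refers to this sequence, with $N,\alpha,\beta$ fixed. *The constants in $c$, $C$ and $O(\cdot)$ do not depend on $N,\alpha,\beta,\epsilon$.* All inequalities are asserted far enough along the sequence.

At a maximizer $(y_0,\xi)$, write
$$x_0=\exp_{y_0}\xi,\quad r=|\xi|,\quad e=\xi/r,\quad\psi=K\chi\omega(r),\quad J=K\chi\omega'(r),\quad\mu=J/r.$$
Then $\psi=\mathcal D_u\le Cr$ and $\rho\psi=Jr=\mu r^2$. Since $\omega'(r)\geq cr$, it follows that
$$J\le C,\qquad\mu\to\infty,\qquad r\to0,\qquad r=o(\theta),\qquad r\le J=o(\theta\mu). \tag{4.2}$$
Set $q=N\psi\nabla\phi(y_0)/r$. Then $|q|\le CNJ=o(\theta\mu)$.

### 4.3. First and second variations

Use normal coordinates at $y_0$. Let $P_v$ be radial parallel transport from $y_0$ to $\exp_{y_0}v$. The function
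$$Z(v,\eta)=\mathcal D_u(\exp_{y_0}v,P_v\eta)-K\chi(\exp_{y_0}v)\,\omega(|\eta|)$$
has its maximum, zero, at $(0,\xi)$.

Let $p=du(y_0)$ and $Y=\nabla^2u(y_0)$. Write $u=l+\bar u$, where $l(x)=u(y_0)+p\cdot x$ in these coordinates. We use three facts.

1. The coordinates of $\exp_{\exp v}(P_v\eta)$ are $v+\eta+\Xi(v,\eta)$. Here $\Xi$ is smooth, $\Xi(0,\eta)=0$, and $\Xi=O(|v|^3+|\eta|^3)$, because the Christoffel symbols vanish at the origin. At $(0,\xi)$, its first derivatives are $O(r^2)$ and its second derivatives are $O(r)$.

2. The contribution $\mathcal D_l$ is smooth, vanishes for $v=0$, and is $O(|\eta|^2)$. At $(0,\xi)$, its pure $v$-derivatives are $O(r^2)$, its mixed second derivatives are $O(r)$, and its pure $\eta$-derivatives vanish.

3. We have $d\bar u(P_v\eta)=Y(v,\eta)+o(|v|)$. If $y_0\in\Omega$, the next Taylor term is $\frac12\nabla^3\bar u(v,v,\eta)$. The tensor $\nabla^3\bar u(y_0)$ is symmetric, by the Ricci identity and $d\bar u(y_0)=0$.

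The condition $\partial_\eta Z=0$ says that the coordinate gradient of $\bar u$ at $x_0$ is $Je$. Consequently,
$$\partial_vZ=r\big(\mu e-Ye+q+O(r)\big).$$

Suppose $y_0\in\partial\Omega$. Then $|Y|\le C$, so $\partial_vZ=J(e+o(1))$. By maximality, this vector is a positive multiple of the outer normal. Hence the geodesic from $y_0$ to $x_0$ lies outside $\overline\Omega$, apart from its initial point. Then (4.1) gives $\psi\le Cr^2$, contradicting $\mu\to\infty$. Thus $y_0\in\Omega$, and
$$Ye=\mu e+q+O(r). \tag{4.3}$$

Let $X$ be the coordinate Hessian of $u$ at $x_0$. The Hessian of $Z$, evaluated on $(v,w)$, has the form
$$\mathcal H(v)+2\mathcal B(v,w)-S(w)\le0,\qquad S=\mu(I-\theta\,e\otimes e)-X. \tag{4.4}$$
If $x_0\in\partial\Omega$, take $X$ from inside. The gradient of $Z$ still vanishes, so (4.4) holds on a half-space of directions, and hence in all directions by evenness.

In particular $S\ge0$. Since $W(x_0)$ has positive trace, $|X|\le C\mu$. The three facts now give
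$$\mathcal B(v,w)=(X-Y)(v,w)+\rho\langle q,v\rangle\langle e,w\rangle+O(r)|v||w|, \tag{4.5}$$
$$\mathcal H=X-Y-\nabla_\xi\nabla^2\bar u+N\psi\nabla^2\phi-\frac\rho\mu\,q\otimes q+O(\psi).$$

Identify tensors at $x_0$ and $y_0$ by parallel transport, and write $V=W(x_0)$ and $W=W(y_0)$. The parallel and coordinate frames differ by $O(r^2)$. Hence
$$\nabla^2\bar u(x_0)=X+O(\psi),\qquad \nabla^2l(x_0)=\nabla_\xi\nabla^2l(y_0)+O(r^2),$$
and so
$$X-\nabla_\xi\nabla^2\bar u=\nabla^2u(x_0)-\nabla_\xi\nabla^2u+O(\psi).$$

Next, we have
$$u(x_0)=u(y_0)+p\cdot\xi+\psi,\quad du(x_0)=p+Je+O(r^2),\quad Y\xi=Je+N\psi\nabla\phi+O(r^2).$$
Taylor expansion of $A[u]=A(x,u,du)$ therefore gives
$$A[u](x_0)-A[u](y_0)-\nabla_\xi A[u]=\mathcal M-N\psi A_p\cdot\nabla\phi+O(\psi),$$
where
$$\mathcal M=A(p+Je)-A(p)-JA_p(p)\cdot e$$
and the other arguments of $A$ are frozen at $(y_0,u(y_0))$. Altogether,
$$\mathcal H=V-W-\nabla_\xi W-\mathcal M+N\psi(\nabla^2\phi+A_p\cdot\nabla\phi)-\frac\rho\mu\,q\otimes q+O(\psi), \tag{4.6}$$
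$$X-Y=V-W+O(J),\qquad X=V+O(1). \tag{4.7}$$

### 4.4. Tracing with the linearized operator

Choose an orthonormal eigenbasis $E_i$ of $W$, with eigenvalues $\lambda_i$. Then $F=\operatorname{diag}(F_i)$. Write $\mathcal F=\sum F_i$, and let $e_i,q_i$ be the components of $e,q$. By (4.3),
$$(\lambda_i-\mu)e_i=q_i+O(1)=o(\mu). \tag{4.8}$$
Define
$$I_0=\{i:|\lambda_i|\le\mu/10\},\qquad I_*=\{i:|\lambda_i-\mu|\le\mu/2\}.$$
By (4.8), $e_i=o(1)$ for $i\notin I_*$. So $I_*$ is nonempty. Fix $j\in I_*$ and put
$$F_*=F_j,\qquad\mathcal G=\theta\mu F_*,\qquad\mathcal Q=\frac1\mu\sum_{i\in I_0}F_iq_i^2.$$
From (2.4) and Lemma 5,
$$\mu F_*\ge c,\qquad F_i\le CF_*\ \ (i\notin I_0),\qquad F_*\le C\Big(1+\frac{\lambda_i^2}{\mu^2}\Big)F_i\ \ (\text{all }i). \tag{4.9}$$
Since $|We|\le2\mu$, the last inequality gives
$$\sum_i e_i^2/F_i\le C/F_*. \tag{4.10}$$
Since $J^2/\mu\le2\psi$, Cauchy–Schwarz gives
$$\frac J\mu\sum_{i\in I_0}F_i|q_i|\le\sqrt{2\psi\mathcal F\mathcal Q}. \tag{4.11}$$

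We now contract (4.6) with $F$ and estimate each term.

*The equation.* Since $|Y\xi|\le2J$, the Lipschitz bound on $f$ gives $|F\cdot\nabla_\xi W|\le CJ$. It also gives $F\cdot W=G(W)\le G(V)+CJ$; if $x_0\notin\overline\Omega$, use (4.1) instead. In either case $c\le G(V)\le C$.

*The term $\mathcal M$.* Apply (1.2) to the vector $E_i-e_ie$, which is orthogonal to $e$. This gives $\mathcal M(E_i)\le CJ^2|e_i|$. For $i\in I_0$, (4.8) gives $|e_i|\le C(1+|q_i|)/\mu$. By (4.2), (4.9) and (4.11),
$$F\cdot\mathcal M\le C\psi\mathcal F+\tfrac1{10}\mathcal Q+o(\mathcal G).$$

*The weight.* By (4.9) and $|q|=o(\theta\mu)$,
$$\frac\rho\mu F(q)\le2\mathcal Q+o(\mathcal G).$$
By (1.3), $\mu F_*\ge c$ and $\psi=o(\theta)$,
$$N\psi\mathcal L\phi\ge N\delta_1\psi\mathcal F-o(\mathcal G).$$

Together these estimates yield
$$F\cdot\mathcal H\ge F\cdot V-G(V)-CJ+(N\delta_1-C)\psi\mathcal F-2.1\,\mathcal Q-o(\mathcal G). \tag{4.12}$$

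### 4.5. Two choices of variation

For any vectors $w_1,\dots,w_n$, (4.4) implies
$$F\cdot\mathcal H+\Theta\le0,\qquad\Theta=\sum_iF_i\big[2\mathcal B(E_i,w_i)-S(w_i)\big]. \tag{4.13}$$

**A rotation.** Let $q_0$ be the projection of $q$ onto $\operatorname{span}\{E_i:i\in I_0\}$. Let $e_*=e+o(1)$ be the normalized projection of $e$ onto $\operatorname{span}\{E_i:i\in I_*\}$. These two vectors are orthogonal.

Let $Q$ be the rotation of their plane, from $q_0$ towards $e_*$, through the angle $2|q_0|/\mu=o(1)$. If $q_0=0$, let $Q=I$. Take $w_i=QE_i-E_i$. Then
$$w_i=\frac{2q_i}\mu(e+o(1))\ \ (i\in I_0),\qquad|w_i|\le\frac{2|q|}\mu\ \ (i\in I_*),\qquad w_i=0\ \text{ otherwise}.$$

Since $|E_i+w_i|=1$, we have $-2W(E_i,w_i)=\lambda_i|w_i|^2$. By (4.5) and (4.7),
$$\begin{aligned}V(E_i)+2\mathcal B(E_i,w_i)-S(w_i)={}&V(QE_i)+\lambda_i|w_i|^2+2\rho q_i\langle e,w_i\rangle\\&-\mu\big(|w_i|^2-\theta\langle e,w_i\rangle^2\big)+O(J|w_i|+|w_i|^2).\end{aligned}$$
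For $i\in I_*$, the terms after $V(QE_i)$ are $o(\theta\mu)$. For $i\in I_0$, they are at least
$$\big[4(\rho+\theta-1)-0.4-o(1)\big]\frac{q_i^2}\mu-\frac{CJ|q_i|}\mu\ \ge\ 3.1\,\frac{q_i^2}\mu-\frac{CJ|q_i|}\mu,$$
by (2.6). Also $\sum F_iV(QE_i)\ge G(V)$ by (2.1). Using (4.9) and (4.11), the resulting value of $\Theta$ satisfies
$$\Theta_1\ge G(V)-F\cdot V+3\mathcal Q-C\psi\mathcal F-o(\mathcal G). \tag{4.14}$$

**A stretch along $e$.** Let $s=\mu-X(e)=S(e)+\theta\mu\ge\theta\mu$. Define $\zeta$ by $\langle\zeta,v\rangle=-\mathcal B(v,e)/\sqrt s$, and take $w_i=-\zeta_ie/\sqrt s$. Since $S(e)\le s$, the resulting value satisfies
$$\Theta_2\ge F(\zeta). \tag{4.15}$$
By (4.3) and (4.5), $-\mathcal B(e,e)=s+o(\theta\mu)\ge s/2$. Together with Cauchy–Schwarz and (4.10), this gives
$$\langle\zeta,e\rangle^2\ge\theta\mu/4,\qquad F(\zeta)\ge c\,\mathcal G\ge c\,\theta. \tag{4.16}$$

### 4.6. Conclusion

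By (4.13), $F\cdot\mathcal H+\frac34\Theta_1+\frac14\Theta_2\le0$. Insert (4.12), (4.14) and (4.15). The coefficient of $\mathcal Q$ is $2.25-2.1>0$. Fix $N$ so large that the coefficient of $\psi\mathcal F$ is nonnegative. Absorbing $o(\mathcal G)$ by (4.16), we obtain
$$\big(F\cdot V-G(V)\big)+\tfrac12F(\zeta)\le CJ. \tag{4.17}$$
Both terms on the left are nonnegative.

**Profile (I).** By (2.1) and (4.17),
$$G(V+\zeta\otimes\zeta)\le F\cdot V+F(\zeta)\le C.$$
So $T_V(\zeta)\le C$ by (2.2). Put $B=V/\mu$ and $\zeta'=\zeta/\langle\zeta,e\rangle$. Then $|B|\le C$ and $\langle e,\zeta'\rangle=1$. By (4.16) and $\theta\ge0.9$,
$$T_B(\zeta')\le C\mu^{-k}\le C\sigma_k(B).$$
Since $S(e)\ge0$, we also have $B(e)\le\alpha+o(1)$. Lemma 4 gives
$$\max\{\alpha+o(1),\,C\mu^{-k}\}\ge c_0,$$
with $c_0$ independent of $\alpha$. For $\alpha=\min\{c_0/2,1/10\}$ this is a contradiction. Hence
$$\mathcal D_u(y,\xi)\le C_1|\xi|^{1+\alpha} \tag{4.18}$$
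with $C_1$ depending only on the data.

**Profile (II).** Take $\beta=\alpha/2$. By (4.18), $J\le2\psi/r\le2C_1r^\alpha$. By (4.16) and (4.17),
$$\tfrac12\beta r^\beta\le\theta\le CJ\le2CC_1r^{2\beta}.$$
This contradicts $r\to0$. So $K$ is bounded independently of $\epsilon$.

Letting $\epsilon\to0$ gives $\mathcal D_u(y,\xi)\le C_2|\xi|^2$, with $C_2$ depending only on the data. Hence $\nabla^2u\le2C_2\,g$. Since $\operatorname{tr}W>0$, the Hessian is also bounded below. ∎
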